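\documentclass[reqno,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\jp}{\langle p\rangle}
\newcommand{\jq}{\langle q\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\cT}{\mathcal T}
\newcommand{\fF}{\mathfrak F}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\it #1}}

\title[The Einstein-Vlasov-Maxwell-Landau system]{Future stability and thermalization for the Einstein-Vlasov-Maxwell-Landau system}
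\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cosmic expansion does not switch off Coulomb collisions: the plasma becomes dilute, but it cools fast enough to keep its collision frequency constant. We prove that cold FLRW solutions of the Einstein-Vlasov-Maxwell-Landau system with a positive cosmological constant exist globally and are future stable, without symmetry assumptions on the perturbation. Their density, collision frequency and isotropic momentum profile may be large. The perturbed spacetimes are future geodesically complete, and the plasma converges to a local Maxwellian. The proof treats the late-time dynamics as a classical limit, with a light speed $c$ proportional to the scale factor, and rests on a uniform-in-$c$ coercivity estimate in polynomially weighted spaces.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

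\section{Introduction}

Most of the ordinary matter in the universe is ionized. Its kinetic description in general relativity is the Einstein-Vlasov-Maxwell-Landau (EVML) system, in which charged particles move in the gravitational and electromagnetic fields they generate and undergo Coulomb collisions. When the cosmological constant is positive, two basic questions arise. Are the homogeneous and isotropic (FLRW) solutions stable to the future? What is the final state of the plasma?

Stability is known for a neutral collisionless gas \cite{R13}. One might expect collisions to be harmless, because for a bounded cross section their rate is $O(a^{-3})$, where $a(t)\approx\mathrm e^t$ is the scale factor. This reasoning fails for Coulomb collisions. Their rate is proportional to $(\text{density})\times(\text{temperature})^{-3/2}$, and the temperature falls like $a^{-2}$. The collision operator, a quasilinear second order term, therefore acts at full strength forever. There is also no equilibrium to linearize around, since relativistic Maxwellians of massive particles are not solutions in an expanding universe.

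Our starting point is that, in comoving momenta, the collision term is exactly the relativistic Landau operator with light speed $c(t)=c_0a(t)$. The evolution thus performs a classical limit by itself. This lets us use the main idea of Cao, He, Lei and Xiao \cite{CHLX}, who obtained coercivity uniformly in $c$ by comparison with the classical operator. The proof has three ingredients:

$\bullet$ a uniform-in-$c$ coercivity estimate with polynomial weights, whose defect on the null space can be made arbitrarily small;

$\bullet$ a top order energy for the metric, the electromagnetic field and the particles, which grows more slowly than the universe expands;

$\bullet$ a lower order energy around the local Maxwellian, which stays bounded and yields thermalization.

\subsection{Related Works}

\subsubsection{Expanding Spacetimes}
Friedrich \cite{Fr} proved the stability of de Sitter space, and Ringstr\"om \cite{R08} developed an approach by wave gauges that accommodates matter. Future stability with a positive cosmological constant has since been shown for electromagnetic and scalar fields \cite{Sv}, for fluids \cite{RS,Ol} and for Vlasov matter \cite{R13}. Large Gowdy symmetric Vlasov solutions are treated in \cite{AR}. Our gauge is a version of Oliynyk's conformal wave gauge \cite{Ol}.

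\subsubsection{Collisional Matter in Cosmology}
Local existence for the Einstein-Maxwell-Boltzmann system goes back to Bancel and Choquet-Bruhat \cite{BCB}. Spatially homogeneous Boltzmann solutions are studied in \cite{NT,Lee,LLN}. Strain, Taylor and Velozo Ruiz \cite{STV} recently proved stability results for the massless Boltzmann equation on prescribed FLRW spacetimes. These works do not cover the Landau operator.

\subsubsection{The Landau Equation}
The near-Maxwellian theory is due to Guo \cite{G02,G12}, and to Carrapatoso and Mischler \cite{CM} for polynomial weights. For large homogeneous data, Guillen and Silvestre \cite{GS} proved global regularity, and Carrapatoso, Desvillettes and He \cite{CDH} proved convergence to equilibrium. In special relativity, Strain and Guo \cite{SG} constructed global solutions of the Vlasov-Maxwell-Landau system near equilibrium, and \cite{CHLX} studies its limit $c\to\infty$. Far from equilibrium there are weak solutions \cite{ST} and conditional estimates \cite{HSTT}. We know of no earlier global result for Coulomb collisions coupled to the Einstein equations.

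We borrow from \cite{CHLX} the comparison of the relativistic and classical kernels, and the use of decreasing weights in place of momentum derivatives. The coercivity estimate of \cite{CHLX} is set in a space weighted by the relativistic Maxwellian, which would change with $t$ here, so we prove a different one. The splitting around a local Maxwellian follows Liu, Yang and Yu \cite{LYY}.

\subsection{The Einstein-Vlasov-Maxwell-Landau system}
Consider two species of equal mass and charges $\pm e$, with $e>0$. We normalize the mass, the physical light speed and $8\pi G$ to $1$, and the cosmological constant to $3$. The unknowns are a Lorentzian metric $\tilde g$, a two-form $\fF$ and densities $f_\pm\ge0$ on the future mass shell. Let $\tilde p^\mu$ be the components of the momentum in an orthonormal frame, so that $\tilde p^0=\sqrt{1+|\tilde p|^2}$, and let $\mathbf X$ be the geodesic spray. The system is
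\begin{equation}\label{EVML}
\begin{aligned}
&\mathrm{Ric}(\tilde g)-\tfrac12R(\tilde g)\tilde g+3\tilde g=T,\qquad \mathrm d\fF=0,\qquad \tilde\nabla^\nu\fF_{\mu\nu}=J_\mu,\\
&\big(\mathbf X\pm e\fF^I{}_\mu\tilde p^\mu\pa_{\tilde p^I}\big)f_\pm=\kappa_*\tilde p^0\,\mathcal C^1(f_++f_-,f_\pm),
\end{aligned}
\end{equation}
where $\kappa_*>0$ is a constant and
\[
T_{\mu\nu}=\int\tilde p_\mu\tilde p_\nu(f_++f_-)\frac{\mathrm d\tilde p}{\tilde p^0}+\fF_{\mu\alpha}\fF_\nu{}^\alpha-\tfrac14\tilde g_{\mu\nu}\fF_{\alpha\beta}\fF^{\alpha\beta},\qquad
J_\mu=e\int\tilde p_\mu(f_+-f_-)\frac{\mathrm d\tilde p}{\tilde p^0}.
\]
We need the collision operator for every light speed $c\in[1,\infty]$. Put
\[
p^0=\sqrt{c^2+|p|^2},\qquad\gamma_p=\frac{p^0}c,\qquad\gamma=\gamma_p\gamma_q-\frac{p\cdot q}{c^2},\qquad r=c\sqrt{\gamma^2-1},\qquad\Lambda=\frac{\gamma^2}{\gamma_p\gamma_qr^3},
\]
with $\gamma_p=\gamma=1$ and $r=|p-q|$ if $c=\infty$. Then
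\begin{align*}
&\mathcal C^c(f,u)=\nabla_p\cdot\int_{\R^3}\Phi^c(p,q)\big[f(q)\nabla u(p)-u(p)\nabla f(q)\big]\dd q,\qquad\Phi^c=\Lambda\mathcal S,\\
&\mathcal S=r^2I_3-(p-q)\otimes(p-q)+(\gamma-1)(p\otimes q+q\otimes p).
\end{align*}
The expression $\tilde p^0\mathcal C^1$ is Lorentz invariant. Collisions conserve the number of each species and the total four-momentum. Hence the kinetic equations imply $\dv J=0$, and together with the Maxwell equations they imply $\dv T=0$.

Initial data on a flat torus $\T^3$ consist of a metric $\hat g$, a second fundamental form $\hat K$ (positive for expansion), fields $E,B$ and densities $f_\pm$. With $\tilde e_0$ the unit normal, they must satisfy the constraints
\begin{equation}\label{constr}
\begin{gathered}
R(\hat g)+(\operatorname{tr}\hat K)^2-|\hat K|^2=6+2T(\tilde e_0,\tilde e_0),\qquad\dv\hat K-\mathrm d\operatorname{tr}\hat K=T(\tilde e_0,\cdot),\\
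\dv E=J^0,\qquad\dv B=0.
\end{gathered}
\end{equation}

\subsection{Reformulation}

\subsubsection{Comoving momenta and FLRW solutions}
For a pair $f=(f_+,f_-)$ write $f^\sharp=\frac12(f_++f_-)$ and
\[
Q^c(f,u)=\big(\mathcal C^c(f^\sharp,u_+),\mathcal C^c(f^\sharp,u_-)\big).
\]
A scalar function is identified with the pair whose entries both equal it. Given a scale factor with $a(0)=1$, an initial density $\rho_0$ and an initial temperature $c_0^{-2}$, set
\[
c=c_0a(t),\qquad p=c\tilde p,\qquad f_\pm=\tfrac12\rho_0c_0^3F_\pm(t,x,p),\qquad\kappa=\kappa_*\rho_0c_0^3.
\]
The constant $\kappa$ is the collision frequency. We have $\Phi^1(\tilde p,\tilde q)=c\,\Phi^c(p,q)$, and this factor $c$, the two derivatives and the measure $\mathrm d\tilde q$ cancel. Thus $\tilde g=-\mathrm dt^2+a^2\mathrm dx^2$, $\fF=0$, $F_\pm=\bar F(t,|p|)$ solves \eqref{EVML} if
\begin{equation}\label{FLRW}
\pa_t\bar F=\kappa Q^{c}(\bar F,\bar F),\qquad\dot a=Ha,\qquad H=\sqrt{1+\bar\rho/3},\qquad\bar\rho=\rho_0a^{-3}\int\gamma_p\bar F\dd p.
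\end{equation}
Indeed, conservation of energy in collisions gives the second Friedmann equation
\begin{equation}\label{Hdot}
\dot H=-\tfrac12(\bar\rho+\bar P),\qquad\bar P=\rho_0a^{-3}\int\frac{|p|^2}{3c^2\gamma_p}\bar F\dd p.
\end{equation}
The solutions constructed below satisfy
\begin{equation}\label{abounds}
\mathrm e^t\le a\ls\mathrm e^t,\qquad0\le H-1\ls a^{-3},\qquad|\dot H|\ls a^{-3}.
\end{equation}
In the rest of this subsection we fix one of them and put $D=F-\bar F$.

\subsubsection{The reduced Einstein equations}
Let $\mathrm dx^0=\mathrm dt/a$, so that $\pa_0=a\pa_t$, and let $\mathcal H=aH$. Write
\[
\tilde g=a^2g,\qquad g=\eta+h=-n^2(\mathrm dx^0)^2+g_{ij}(\mathrm dx^i+\beta^i\mathrm dx^0)(\mathrm dx^j+\beta^j\mathrm dx^0),
\]
where $\eta$ is the Minkowski metric. We use the $g$-orthonormal frame $e_0=n^{-1}(\pa_0-\beta^i\pa_i)$, $e_I=e_I^i\pa_i$, where $(e_I^i)=(g_{ij})^{-1/2}$. Let $E,B$ be the electric and magnetic parts of $\fF$ in this frame. The physical fields are $a^{-2}(E,B)$. Put
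\[
Z=(\pa_0h,\nabla_xh,\,ah_{0\mu},\,E,\,B).
\]
Below, $O(h)$ is a smooth function of $h$ vanishing at $0$, and $O(Z)$, $O(Z^2)$ are linear and quadratic forms in $Z$ with coefficients smooth in $h$. All coefficients are bounded in $t$.

Let $\Gamma^\alpha_{\mu\nu}$ be the Christoffel symbols of $g$, let $\Gamma^\alpha=g^{\mu\nu}\Gamma^\alpha_{\mu\nu}$, and move indices with $g$. The conformal transformation law gives
\begin{equation}\label{Ric}
\begin{aligned}
\mathrm{Ric}(\tilde g)_{\mu\nu}={}&-\tfrac12g^{\alpha\beta}\pa_\alpha\pa_\beta h_{\mu\nu}+\pa_{(\mu}\Gamma_{\nu)}+O(Z^2)+2\mathcal H\Gamma^0_{\mu\nu}\\
&-2(\pa_0\mathcal H-\mathcal H^2)\delta^0_\mu\delta^0_\nu-\big((\pa_0\mathcal H+2\mathcal H^2)g^{00}-\mathcal H\Gamma^0\big)g_{\mu\nu}.
\end{aligned}
\end{equation}
Our gauge condition is $\mathcal G_\mu:=2ah_{0\mu}-\Gamma_\mu=0$. With $S=T-\frac12(\operatorname{tr}_{\tilde g}T)\tilde g$, the reduced equations are
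\begin{equation}\label{reduced}
\mathrm{Ric}(\tilde g)_{\mu\nu}+\pa_{(\mu}\mathcal G_{\nu)}+\mathcal H\mathcal G^0g_{\mu\nu}=3a^2g_{\mu\nu}+S_{\mu\nu}.
\end{equation}
To expand them, use \eqref{abounds} to write
\begin{align*}
2\mathcal H\Gamma^0_{\mu\nu}&=a(\pa_0h_{\mu\nu}-\pa_\mu h_{0\nu}-\pa_\nu h_{0\mu})+aO(h)O(Z)+a^{-2}O(Z),\\
\pa_{(\mu}(2ah_{\nu)0})&=a(\pa_\mu h_{0\nu}+\pa_\nu h_{0\mu})+a^2(\delta^0_\mu h_{0\nu}+\delta^0_\nu h_{0\mu})+a^{-2}O(Z),\\
2a\mathcal Hg^{0\alpha}h_{0\alpha}&=-2a^2h_{00}+aO(h)O(Z)+a^{-2}O(Z),\\
-3a^2(g^{00}+1)&=3a^2h_{00}+aO(h)O(Z),
\end{align*}
and note that $|\pa_0\mathcal H+2\mathcal H^2-3a^2|\ls a^{-1}$. Subtract the equation of the FLRW solution, whose source we call $\bar S$, and multiply by $2n^2$. With $\mathcal W=-n^2g^{\alpha\beta}\pa_\alpha\pa_\beta=\pa_0^2-2\beta^i\pa_0\pa_i-n^2g^{ij}\pa_i\pa_j$ we obtain
\begin{equation}\label{wave}
\begin{gathered}
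\mathcal Wh_{\mu\nu}+2a\pa_0h_{\mu\nu}+2a^2\big(\delta^0_\mu h_{0\nu}+\delta^0_\nu h_{0\mu}+h_{00}\eta_{\mu\nu}\big)=\mathcal R_{\mu\nu},\\
\mathcal R=aO(h)O(Z)+O(Z^2)+a^{-1}\big(O(h)+O(Z)\big)+2n^2(S-\bar S).
\end{gathered}
\end{equation}
The electromagnetic part of $S$ is $a^{-2}O(Z^2)$. The particle part is $\rho_0a^{-1}$ times a linear combination, with coefficients smooth in $h$, of the moments $\int p^\mu p^\nu(cp^0)^{-1}F^\sharp\dd p$. Note that $|p^\mu p^\nu(cp^0)^{-1}|\le\gamma_p$.

\subsubsection{The Maxwell and kinetic equations}
The Maxwell equations are conformally invariant. Contracting their three-form version with $e_0$ gives the evolution equations
\begin{equation}\label{maxwell}
\pa_0(E,B)+\mathsf A^i(h)\pa_i(E,B)=O(Z^2)-\Big(\frac{e\rho_0n}2\int\frac p{p^0}(D_+-D_-)\dd p,\ 0\Big),
\end{equation}
where the matrices $\mathsf A^i$ are symmetric.

Let $\omega^I{}_{\mu\nu}=g(\nabla_{e_\mu}e_\nu,e_I)=O(Z)$. Then $\omega^I{}_{00}=e_I(\log n)$. Since $e_I(a)=0$, the $\tilde g$-orthonormal frame $a^{-1}e_\mu$ has connection coefficients $a^{-1}(\omega^I{}_{\mu\nu}+\delta^I_\mu e_\nu(\log a))$. The last term is the redshift, and the substitution $p=c\tilde p$ removes it. Dividing the kinetic equations by $\mathbf Xt=\tilde p^0/n$, we find
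\begin{equation}\label{kinetic}
\pa_tF+\cT F=\kappa nQ^{c}(F,F),\qquad\cT=v\cdot\nabla_x+\Psi\cdot\nabla_p,
\end{equation}
where
\begin{equation}\label{vPsi}
v^i=\frac1a\Big(ne^i_I\frac{p^I}{p^0}-\beta^i\Big),\qquad
\Psi^I_\pm=-\frac na\,\omega^I{}_{\mu\nu}\frac{p^\mu p^\nu}{p^0}\pm\frac{ec_0n}a\Big(E+\frac p{p^0}\times B\Big)^I.
\end{equation}
We call \eqref{wave}--\eqref{kinetic} the \emph{reduced system}. Its initial data for $h$ are
\begin{equation}\label{data}
\begin{gathered}
h_{0\mu}=0,\qquad h_{ij}=\hat g_{ij}-\delta_{ij},\qquad\pa_0h_{ij}=2\big(\hat K_{ij}-H(0)\hat g_{ij}\big),\\
\pa_0h_{00}=-\hat g^{ij}\pa_0h_{ij},\qquad\pa_0h_{0i}=\hat g^{jk}\big(\pa_j\hat g_{ki}-\tfrac12\pa_i\hat g_{jk}\big).
\end{gathered}
\end{equation}
The second line says that $\mathcal G=0$ at $t=0$.

\subsection{Notations}
\begin{itemize}
\item \textbf{Constants.} $C$ and $\delta$ are large and small positive constants that may change from line to line, and $\ls$, $\approx$ have the usual meaning. In Section \ref{s2} they do not depend on $c$. In Section \ref{s3} they do not depend on $c_0$ or $\rho_0$. In Sections \ref{s4} and \ref{s5} they may depend on the FLRW solution.
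\item \textbf{Norms.} $(\cdot,\cdot)$ and $|\cdot|$ refer to integration in $p$, summed over the species. Norms written $\|\cdot\|$ involve integration in $x$. We put $\pa^\alpha=\pa_x^\alpha$ and $\jp=\sqrt{1+|p|^2}$, and we often write $Q$ for $Q^c$.
\item \textbf{Maxwellians.} Let $\Pi f=\int(f_+,f_-,pf^\sharp,|p|^2f^\sharp)\dd p\in\R^6$, $M_*=(2\pi)^{-3/2}\mathrm e^{-|p|^2/2}$ and $U_*=\Pi M_*$. For $U$ near $U_*$, $M_U$ is the pair of classical Maxwellians with common velocity and temperature such that $\Pi M_U=U$. Recall that $Q^\infty(M_U,M_U)=0$ and $\Pi Q^\infty(f,f)=0$.
\end{itemize}

\subsection{Function spaces}
We use the weights
\[
w_\ell=\Big(1+\frac{|p|^2}{2\ell}\Big)^{\ell/2},\qquad\nabla\log w_\ell=\theta p,\qquad\theta=\frac1{2+|p|^2/\ell}.
\]
Each $w_\ell$ is comparable to $\jp^\ell$, and $w_\ell$ increases to $\mathrm e^{|p|^2/4}$ as $\ell\to\infty$. Let $|u|_\ell=|w_\ell u|_{L^2}$ be the norm of $L^2_\ell$, and let $|u|_{H^1_\ell}=|u|_\ell+|\nabla_pu|_\ell$. Split $\xi\in\R^3$ into its parts parallel and orthogonal to $p$, and put
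\[
\lambda=\frac{\gamma_p}{\jp},\qquad[\xi]^2=\lambda^3|\xi_\parallel|^2+\lambda|\xi_\perp|^2,\qquad|u|^2_{\sigma,\ell}=\int\Big([\nabla(w_\ell u)]^2+\frac{\lambda^2}{\jp}|w_\ell u|^2\Big)\dd p.
\]
Since $\max\{\jp^{-1},c^{-1}\}\le\lambda\le1$, we have, uniformly in $c$,
\begin{equation}\label{equiv}
|u|_{H^1_{\ell-3/2}}\ls|u|_{\sigma,\ell}\ls|u|_{H^1_\ell}.
\end{equation}
In evolution problems the dissipation norm is taken with $c=c(t)$. Given $N\ge7$ and $\ell$, set $\ell_j=\ell+3(N-j)$ for $0\le j\le N$, and $L=\ell_0+3$. Define
\[
\|u\|^2_{X_j}=\sum_{|\alpha|\le j}\int|\pa^\alpha u|^2_{\ell_{|\alpha|}}\dd x,\quad
\|u\|^2_{Y_j}=\sum_{|\alpha|\le j}\int|\pa^\alpha u|^2_{\sigma,\ell_{|\alpha|}}\dd x,\quad
\|f\|_{H^j_*}=\|f\|_{H^j_xL^2_{10}}.
\]
The inner product of $X_j$ is $\langle\cdot,\cdot\rangle_j$, and $z(t)=\|Z(t)\|_{H^N}$. The \emph{energy class} on a compact time interval is
\[
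h\in C_tH^{N+1}\cap C^1_tH^N,\qquad E,B\in C_tH^N,\qquad D\in C_tX_N\cap L^2_tY_N.
\]
The kinetic equation is understood in the sense of distributions.

\subsection{Main results}
The first result provides the background solutions.

\begin{theorem}[Global FLRW solutions]\label{thm1}
Assume that
\begin{itemize}
\item $\kappa>0$, $N\ge7$ and $\ell\ge\ell_*$, where $\ell_*$ is a number depending only on $\kappa$;
\item $F_0$ is continuous and radial, $0\le F_0\le C_0\mathrm e^{-|p|^2/C_0}$ for some $C_0$, and $\Pi F_0=U_*$.
\end{itemize}
There is $c_*=c_*(\kappa,N,\ell,F_0)$ such that, for all $c_0\ge c_*$ and all $\rho_0>0$, system \eqref{FLRW} has a unique global solution with $\bar F(0)=F_0$, $0\le\bar F\in C([0,\infty);L^2_L)$ and $|\bar F|_{\sigma,L}\in L^2_{\rm loc}$. With $\bar U=\Pi\bar F$ and $\bar G=\bar F-M_{\bar U}$, it satisfies
\begin{equation}\label{bg}
\sup_{t\ge0}|\bar F|^2_L+\int_0^\infty|\bar G|^2_{\sigma,L}\dd t\le C,\qquad|\bar U-U_*|\le\frac C{c_0},\qquad|\pa_t\bar U|\le\frac C{c(t)}.
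\end{equation}
Moreover \eqref{abounds} holds, with constants depending also on $\rho_0$.
\end{theorem}

The second and main result concerns perturbations without symmetry.

\begin{theorem}[Future stability and thermalization]\label{thm2}
Fix a solution given by Theorem \ref{thm1}. There are $\eps_*,C>0$ with the following property. Assume that
\begin{itemize}
\item the data $(\hat g,\hat K,E^{\rm in},B^{\rm in},F^{\rm in})$ satisfy \eqref{constr}, and $F^{\rm in}_\pm\ge0$;
\item $\|\hat g_{ij}-\delta_{ij}\|_{H^{N+1}}+\|\hat K_{ij}-H(0)\delta_{ij}\|_{H^N}+\|(E^{\rm in},B^{\rm in})\|_{H^N}+\|F^{\rm in}-F_0\|_{X_N}\le\eps\le\eps_*$.
\end{itemize}
Then the reduced system has a unique solution on $[0,\infty)\times\T^3$ in the energy class. It solves \eqref{EVML}, and $F_\pm\ge0$. Furthermore:
\begin{itemize}
\item For all $t\ge0$,
\begin{equation}\label{stab}
\|h\|_{H^N}+\|(E,B)\|_{H^{N-1}}+\|F-\bar F\|_{X_{N-1}}\le C\eps,\qquad z+\|F-\bar F\|_{X_N}\le C\eps\mathrm e^{t/4}.
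\end{equation}
\item The spacetime is future causally geodesically complete. As $t\to\infty$, $h$ converges in $H^N$ to a limit whose components $h_{0\mu}$ vanish, and $(E,B)$ converges in $H^{N-1}$.
\item There is $U_\infty\in H^{N-1}(\T^3;\R^6)$ such that
\begin{equation}\label{therm}
\big\|F(t)-M_{U_\infty(x)}\big\|_{L^2_xL^2_\ell}\le C(1+t)^{-N}.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}[Thermalization]
For Vlasov matter the comoving distribution freezes, and its limit retains the shape of the initial profile. By \eqref{therm}, Coulomb collisions instead reduce the final state of the particles to six functions of $x$: two densities, a mean momentum and a temperature. In physical variables the temperature is asymptotic to $c^{-2}$ times a positive function of $x$.
\end{remark}

\begin{remark}[Range of Parameters]
Neither $\kappa$, nor $\rho_0$, nor $F_0-M_*$ has to be small. For a fixed coupling $\kappa_*$, the theorems cover all sufficiently cold states on each curve $\rho_0c_0^3=\text{const}$. These are the curves along which the expansion moves the plasma. We do not treat relativistic initial temperatures or unequal masses.
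\end{remark}

\begin{remark}[Initial Data]
The constraints have many solutions without symmetry. Take any perturbation of $(\hat g,\hat K,E,B)$ with $\dv B=0$ that is small with one more derivative. The other five constraints prescribe the energy, momentum and charge densities of the particles. They can be met by adding to $F_0$ a combination, with small $x$-dependent coefficients, of five fixed pairs of functions compactly supported in $\{F_0>0\}$.
\end{remark}

\begin{remark}[The Einstein-Landau System]
By uniqueness, the conditions $F_+=F_-$ and $\fF=0$ are propagated. So both theorems also hold for the Einstein-Landau system.
\end{remark}

\section{Basic estimates}\label{s2}

This section concerns functions of $p$ alone, and $c\in[1,\infty]$ is a parameter. Constants may depend on the weight exponent, except in Proposition \ref{coer}.

\subsection{Estimates of the collision kernel}
The matrix $\Phi^c(p,q)=\Phi^c(q,p)$ is symmetric and nonnegative, and for $p\ne q$
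\begin{equation}\label{ident}
\Phi^c\Big(\frac p{\gamma_p}-\frac q{\gamma_q}\Big)=0,\qquad\pa_{q_j}\Phi^{c,ij}=2\Lambda(\gamma p-q)_i,\qquad\pa_{p_i}\pa_{q_j}\Phi^{c,ij}=\frac{4\gamma}{p^0q^0r}.
\end{equation}
For $c=1$ see \cite{SG} or \cite[Section 2]{ST}. The general case follows by scaling. Expanding $\mathcal S$, as in \cite[Section 2.2]{CHLX}, one also finds
\begin{equation}\label{Sid}
p\cdot\mathcal Sp=\gamma_p^2|p\times q|^2,\qquad\xi\cdot\mathcal S\xi=r^2|\xi|^2-(q\cdot\xi)^2\quad\text{for }\xi\perp p.
\end{equation}

\begin{lemma}\label{kernel}
There is an absolute constant $m_0$ such that
\begin{gather}
\xi\cdot\Phi^c\xi\ls\frac{\jp\jq^4}{|p-q|}[\xi]^2,\qquad|\pa_{q_j}\Phi^{c,ij}|\ls\frac{\gamma_p^2\jq^3}{|p-q|^2},\qquad\frac{\gamma}{p^0q^0r}\ls\frac{\jq}{c^2|p-q|},\label{kb}\\
|p-q|\,|\Phi^c-\Phi^\infty|+|p-q|^2\big|\pa_{q_j}(\Phi^{c,ij}-\Phi^{\infty,ij})\big|\ls c^{-1}\jp^{m_0}\jq^{m_0}.\label{kd}
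\end{gather}
\end{lemma}
\begin{proof}
The number $r$ is the size of the momentum of either particle in the rest frame of the other. Apply the boost to the rest frame of $q$, and its inverse, to the spacelike vector $(p^0-q^0,p-q)$. The boost does not change the part of $p$ orthogonal to $q$. This and symmetry give
\begin{equation}\label{rb}
\frac{|p-q|}{\gamma_q+|q|/c}\le r\le\Big(\gamma_q+\frac{|q|}c\Big)|p-q|,\qquad|p\times q|\le r\min\{|p|,|q|\}.
\end{equation}
The four-vector $\gamma(p^0,p)-(q^0,q)$ is Minkowski orthogonal to $(p^0,p)$ and has length $r$. Hence $|\gamma p-q|\le\gamma_pr$. Also $\gamma_p/(2\gamma_q)\le\gamma\le2\gamma_p\gamma_q$, so $\Lambda\le4\gamma_p\gamma_qr^{-3}$. By \eqref{Sid}, \eqref{rb} and $\mathcal S\ge0$,
\[
\xi\cdot\mathcal S\xi\ls r^2\big(\lambda^2\jq^2|\xi_\parallel|^2+|\xi_\perp|^2\big).
\]
Since $\gamma_q\le\jq$, these facts give \eqref{kb}.

Next, $0\le\gamma-1\le r^2/(2c^2)$ and $\gamma p-q=(p-q)+(\gamma-1)p$. Each of $\gamma$, $\gamma_p$, $\gamma_q$, $r/|p-q|$ and their inverses differs from $1$ by at most $c^{-1}$ times a polynomial in $\jp,\jq$. Inserting this into the formulas for $\Phi^c$ and $\pa_{q_j}\Phi^{c,ij}$ gives \eqref{kd}.
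\end{proof}

Write
\[
\mathcal C^c(f,u)=\dv\big(\sigma[f]\nabla u+b[f]u\big),\qquad\sigma[f]=\int\Phi^cf\dd q,\qquad b^i[f]=\int\pa_{q_j}\Phi^{c,ij}f\dd q.
\]
Near $p=q$ the kernel of $b$ equals
\[
2\gamma_q^{-2}(p-q)\Big(|p-q|^2-\big(q\cdot(p-q)/q^0\big)^2\Big)^{-3/2}+O(|p-q|^{-1}).
\]
The quadratic form here has determinant $\gamma_q^{-2}$, so the flux through small spheres tends to $8\pi/\gamma_q$. Therefore
\begin{equation}\label{divb}
\dv b[f]=\frac{8\pi}{\gamma_p}f+\int\frac{4\gamma}{p^0q^0r}f(q)\dd q.
\end{equation}

\begin{lemma}\label{coeff}
There are functions $g_1,g_2$ with $|g_1|_{L^6}+|g_2|_{L^2}\ls|f|_{10}$ such that
\begin{gather*}
|\xi\cdot\sigma[f]\xi'|\ls|f|_{10}[\xi][\xi'],\qquad|b[f]|\ls|f|_{10}\lambda^2+\jp^{-3}g_1,\\
|\dv b[f]|\ls|f|_{10}\lambda^2\jp^{-1}+\jp^{-3}g_2.
\end{gather*}
If $f\ge0$ is radial, $\int f=1$ and $|f|_{10}\le R$, then $\xi\cdot\sigma[f]\xi\ge\delta(R)[\xi]^2$.
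\end{lemma}
\begin{proof}
By Cauchy-Schwarz, $\int\jq^4|p-q|^{-1}|f|\dd q\ls\jp^{-1}|f|_{10}$. With \eqref{kb}, \eqref{divb} and $c^{-1}\le\lambda$, this gives the bounds on $\sigma$ and $\dv b$, with $g_2=\jp^3|f|$. In $b[f]$, the region $|p-q|\ge\jp/2$ contributes $C\lambda^2|f|_{10}$. In the other region $\jq\approx\jp$, and we take $g_1=|\cdot|^{-2}*(\langle\cdot\rangle^8|f|)$. It is in $L^6$ by the Hardy-Littlewood-Sobolev inequality.

For the lower bound, there is $R_1(R)$ such that $f$ has mass at least $\frac12$ in $\{R_1^{-1}\le|q|\le R_1\}$. For such $q$ we have $\gamma\gtrsim\gamma_p$ and $r\ls\jp$, so $\Lambda r^2\gtrsim\lambda$ and $\Lambda\gtrsim\gamma_p\jp^{-3}$. By symmetry $\sigma[f]$ is a multiple of the identity on $\R p$ and on $p^\perp$. The first identity in \eqref{Sid} shows that the eigenvalue on $\R p$ is $\gtrsim\lambda^3$. By the second one and \eqref{rb}, the trace of $\mathcal S$ on $p^\perp$ is $2r^2-|p\times q|^2/|p|^2\ge r^2$. So the other eigenvalue is $\gtrsim\lambda$.
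\end{proof}

\subsection{Estimates of the collision operators}
With $w=w_\ell$ and $\tilde u=wu$, integration by parts gives
\begin{equation}\label{form}
(Q(f,u),w^2u)=\sum_\pm\int\big(-\nabla\tilde u_\pm\cdot\sigma[f^\sharp]\nabla\tilde u_\pm+V[f^\sharp]\tilde u_\pm^2\big)\dd p,
\end{equation}
where $V[f]=\theta^2p\cdot\sigma[f]p-\theta p\cdot b[f]+\frac12\dv b[f]$. When $u$ has only finite norms $|u|_\ell$ and $|u|_{\sigma,\ell}$, the left side is defined by the right side.

\begin{lemma}\label{tri}
For $\ell\ge12$,
\begin{align}
|(Q(f,u),w_\ell^2u)|&\ls|f|_{10}|u|^2_{\sigma,\ell},\label{B1}\\
|(Q(f,u),w_\ell^2u')|&\ls|f|_{10}|u|_{H^1_{\ell+3/2}}|u'|_{\sigma,\ell}\ls|f|_{10}|u|_{\sigma,\ell+3}|u'|_{\sigma,\ell}.\label{B2}
\end{align}
If $f\ge0$ is a radial scalar function with $\int f=1$ and $|f|_{10}\le R$, then
\begin{equation}\label{B3}
(Q(f,u),w_\ell^2u)\le-\delta(R)|u|^2_{\sigma,\ell}+C(R)|u|_\ell^2.
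\end{equation}
\end{lemma}
\begin{proof}
Since $\theta|p|\ls\jp^{-1}$, Lemma \ref{coeff} and H\"older's inequality give
\[
\int|V[f^\sharp]|\,|\tilde u|^2\ls|f|_{10}\Big(\int\frac{\lambda^2}{\jp}|\tilde u|^2+|\jp^{-3/2}\tilde u|^2_{L^{12/5}}+|\jp^{-3/2}\tilde u|^2_{L^4}\Big).
\]
By \eqref{equiv} and Sobolev's inequality, $|\jp^{-3/2}\tilde u|_{L^2\cap L^6}\ls|u|_{\sigma,\ell}$. This proves \eqref{B1}. Interpolating between $L^2$ and $L^6$, we can also bound the right side by $s|u|^2_{\sigma,\ell}+C_{s,R}|u|_\ell^2$ for any $s>0$. With the lower bound on $\sigma[f]$ this proves \eqref{B3}.

For \eqref{B2}, note that $|\nabla(w_\ell^2u')|_{L^2}$, taken with the weight $\jp^{-3/2}w_\ell^{-1}$, is $\ls|u'|_{\sigma,\ell}$. Also $\sigma[f^\sharp]\in L^\infty$ and $b[f^\sharp]\in L^\infty+L^6$, with norms $\ls|f|_{10}$. So the flux $\sigma\nabla u+bu$ is bounded in $L^2_{\ell+3/2}$ by $C|f|_{10}|u|_{H^1_{\ell+3/2}}$.
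\end{proof}

\subsection{Difference estimates of the collision operators}

\begin{lemma}\label{diff}
There is an absolute constant $m_1\ge10$ such that, for $\ell\ge12$,
\begin{equation}\label{Qdiff}
\big|\big((Q^c-Q^\infty)(f,u),w_\ell^2u'\big)\big|\ls c^{-1}|f|_{m_1}|u|_{H^1_{\ell+m_1}}|u'|_{\sigma,\ell}.
\end{equation}
Moreover $\Pi Q^c(f,f)=c^{-1}\mathsf B_c(f,f)$, where the bilinear maps $\mathsf B_c$ are uniformly bounded on $L^2_{m_1}$.
\end{lemma}
\begin{proof}
For \eqref{Qdiff}, repeat the proof of \eqref{B2} with \eqref{kd} in place of \eqref{kb}. For a test function $\varphi$,
\begin{equation}\label{weak}
\int\mathcal C^c(f,u)\varphi\dd p=\iint f(q)u(p)\Big[\Phi^{c,ij}\pa_{ij}\varphi+\big(\pa_{p_j}\Phi^{c,ij}-\pa_{q_j}\Phi^{c,ij}\big)\pa_i\varphi\Big]\dd q\dd p.
\end{equation}
Take $\varphi=1,p,|p|^2$ and subtract the same formula for $c=\infty$. By \eqref{kd} and symmetry, the resulting kernel is at most $c^{-1}|p-q|^{-2}$ times a polynomial. Young's inequality and $\Pi Q^\infty(f,f)=0$ finish the proof.
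\end{proof}

\subsection{Uniform coercivity}
Let $\mathcal L^cu=-Q^c(M_*,u)-Q^c(u,M_*)$. The following estimate is the key to both theorems.

\begin{proposition}\label{coer}
For every $\vartheta>0$ there are $\ell_\vartheta$ and $\delta>0$ such that, for all $\ell\ge\ell_\vartheta$ and $c\ge\sqrt\ell$,
\begin{equation}\label{coer0}
(\mathcal L^cu,w_\ell^2u)\ge\delta|u|^2_{\sigma,\ell}-\vartheta|u|_\ell^2.
\end{equation}
If $\Pi u=0$, the last term can be omitted.
\end{proposition}
\begin{proof}
In this proof the constants do not depend on $\ell$. Write $\tilde u=w_\ell u$ and $\mathfrak a(\tilde u)=(\mathcal L^cu,w_\ell^2u)$, and let $\sigma,b,V$ be the coefficients belonging to $M_*$.

\step{Step 1. A uniform G\aa rding inequality.}
We have $b=\int\Phi^cqM_*\dd q$. The first identity in \eqref{ident} gives
\[
p\cdot b=\frac1{\gamma_p}\int\gamma_q\,(p\cdot\Phi^cp)\,M_*\dd q\ge\frac{p\cdot\sigma p}{\gamma_p}.
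\]
Since $c^2\ge\ell$, we have $\gamma_p\le1+|p|^2/(2\ell)$, that is, $\theta\le1/(2\gamma_p)$. By \eqref{divb} and \eqref{kb}, $\dv b\ls\lambda^2\jp^{-1}$. Hence, by Lemma \ref{coeff},
\begin{equation}\label{Vb}
-V\ge\frac{\theta\,p\cdot\sigma p}{2\gamma_p}-\frac12\dv b\ge\big(\delta\min\{|p|^2,\ell\}-C\big)\frac{\lambda^2}{\jp}.
\end{equation}
For large $\ell$ it follows that $-V\ge\lambda^2\jp^{-1}$ outside a fixed ball, and $-V\ge-C$ inside it.

The remaining part of $-\mathfrak a$ is
\[
\mathcal K=(Q(u,M_*),w_\ell^2u)=-\sum_\pm\int w_\ell\big(\sigma[u^\sharp]\nabla M_*+b[u^\sharp]M_*\big)\cdot(\nabla\tilde u_\pm+\theta p\tilde u_\pm)\dd p.
\]
Here $w_\ell M_*\ls\mathrm e^{-|p|^2/4}$ and $\theta\le\frac12$. If $\ell\ge m_1+2$, then $w_\ell\ge w_{m_1+2}$, so $|u|_{m_1}\ls|\jp^{-2}\tilde u|_{L^2}$. Lemma \ref{coeff} gives $|\mathcal K|\ls|\jp^{-2}\tilde u|_{L^2}|u|_{\sigma,\ell}$. With \eqref{form} we conclude that
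\begin{equation}\label{gard}
\mathfrak a(\tilde u)\ge\delta_1|u|^2_{\sigma,\ell}-C_1|\jp^{-2}\tilde u|^2_{L^2}.
\end{equation}

\step{Step 2. Comparison with the classical operator.}
Consider sequences $\ell^{(k)}\to\infty$, $c^{(k)}\ge\sqrt{\ell^{(k)}}$ and $\tilde u_k$, with $|\jp^{-2}\tilde u_k|_{L^2}=1$ and $\mathfrak a_k(\tilde u_k)\le1$. By \eqref{gard}, $\jp^{-3/2}\tilde u_k$ is bounded in $H^1$. Along a subsequence it converges weakly to some $\jp^{-3/2}\tilde u$, and $\jp^{-2}\tilde u_k\to\jp^{-2}\tilde u$ strongly in $L^2$. In particular $\tilde u\neq0$, and $u_k\to u=\mathrm e^{-|p|^2/4}\tilde u$ in $L^2_{m_1}$.

By \eqref{kd} and \eqref{divb}, $\sigma$ and $V$ converge locally uniformly to their values for $c=\infty$ and $\theta=\frac12$. The terms $\mathcal K_k$ converge too. Indeed, by \eqref{kd} and Lemma \ref{coeff} the first factor of the integrand converges strongly in every polynomially weighted $L^2$ space, while the second converges weakly. The integrands containing $\sigma$ and $-V$ are nonnegative outside a fixed ball, so they are lower semicontinuous. Thus
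\[
(\mathbf L\tilde u,\tilde u)\le\liminf_{k\to\infty}\mathfrak a_k(\tilde u_k),\qquad\mathbf L=M_*^{-1/2}\mathcal L^\infty M_*^{1/2}.
\]
Moreover, by \eqref{Vb}, $\tilde u$ has finite classical dissipation norm
\[
\int\big(\nabla\tilde u\cdot\sigma\nabla\tilde u+\jp^{-1}|\tilde u|^2\big)\dd p,\qquad\sigma=\sigma^{c=\infty}[M_*].
\]
Now $\mathbf L$ is the classical linearized two-species Landau operator. On this space its form is nonnegative, and it vanishes exactly on $M_*^{1/2}\operatorname{span}\{(1,0),(0,1),p_i(1,1),|p|^2(1,1)\}$; see \cite{G02,G12}. Therefore $\liminf\mathfrak a_k(\tilde u_k)\ge0$. If $\Pi u_k=0$ for all $k$, then $\tilde u$ is orthogonal to the null space, and the lower limit is positive.

\step{Step 3. Conclusion.}
By Step 2 and contradiction, for all large $\ell$ and all $c\ge\sqrt\ell$ we have $\mathfrak a(\tilde u)\ge-\frac\vartheta2|\jp^{-2}\tilde u|^2_{L^2}$. In the same way there is $\delta_2>0$ such that $\mathfrak a(\tilde u)\ge\delta_2|\jp^{-2}\tilde u|^2_{L^2}$ if $\Pi u=0$. Take a convex combination of each inequality with \eqref{gard}, giving \eqref{gard} a small weight.
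\end{proof}

From now on $\vartheta=1/(40\kappa)$, $\ell_*=\max\{\ell_\vartheta,m_1+2\}$ and $c_0\ge\sqrt L$. By Proposition \ref{coer}, \eqref{B1} and \eqref{B2}, we can fix $\eps_1>0$ with the following property. Let $\ell'\in\{\ell_0,\dots,\ell_N,L\}$, $c\ge c_0$ and $|f-M_*|_{10}+|U-U_*|\le4\eps_1$. Then
\begin{equation}\label{coer1}
\big(Q(f,u)+Q(u,M_U),w_{\ell'}^2u\big)\le-\delta|u|^2_{\sigma,\ell'}+\vartheta|u|^2_{\ell'},
\end{equation}
and the last term can be omitted if $\Pi u=0$.

\section{Global existence of the FLRW solutions}\label{s3}

\noindent{\it Proof of Theorem \ref{thm1}.}
By Proposition \ref{lochom} there is a unique local solution. It is nonnegative and radial, it has mass one, and it continues as long as $|\bar F|_L$ stays bounded. Since $H\ge1$, we have $c\ge c_0\mathrm e^t$.

\step{Step 1. The classical flow.}
Let $F^\infty$ solve $\pa_tF^\infty=\kappa Q^\infty(F^\infty,F^\infty)$ with $F^\infty(0)=F_0$. We use two known results.
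\begin{itemize}
\item By \cite[Theorem 1.2 and Section 2]{GS}, there is a unique global classical solution. It is continuous up to $t=0$, bounded by a Maxwellian on bounded time intervals, and of Schwartz class for $t>0$. Its Fisher information is nonincreasing.
\item By \cite{CDH}, each polynomial moment of $F^\infty$ grows at most linearly in $t$. By Theorem 2 there, the entropy relative to $M_*$ decays faster than any power of $t$. Hence so does $|F^\infty-M_*|_{L^1}$.
\end{itemize}
By \eqref{B3} with $c=\infty$, $F^\infty\in L^2(0,T;H^1_{\ell'})$ for all $T$ and $\ell'$. The Fisher information bounds $|F^\infty|_{L^3}$ for $t\ge1$. H\"older's inequality gives
\[
|f|_L^2\le|w_L^8f|_{L^1}^{1/4}\,|f|_{L^1}^{1/4}\,|f|_{L^3}^{3/2},
\]
so $|F^\infty(t)-M_*|_L\to0$. Fix $T_1$ with $|F^\infty(T_1)-M_*|_L\le\eps_1/4$.

\step{Step 2. The interval $[0,T_1]$.}
The difference $u=\bar F-F^\infty$ satisfies
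\[
\pa_tu=\kappa\big[Q^c(\bar F,u)+Q^c(u,F^\infty)+(Q^c-Q^\infty)(F^\infty,F^\infty)\big],\qquad u(0)=0.
\]
As long as $|u|_L\le1$, the estimates \eqref{B3}, \eqref{B2} and \eqref{Qdiff} give
\[
\ddt|u|_L^2+\delta|u|^2_{\sigma,L}\ls\big(1+|F^\infty|^2_{H^1_{L+m_1}}\big)\big(|u|_L^2+c_0^{-2}\big).
\]
For large $c_0$, Gronwall's lemma shows that $\bar F$ exists on $[0,T_1]$, that $|u|_L\ls c_0^{-1}$ there, and that $\int_0^{T_1}|\bar F|^2_{\sigma,L}\dd t\ls1$.

\step{Step 3. The interval $[T_1,\infty)$.}
Assume that $|\bar F-M_*|_L\le\eps_1$ on $[T_1,T]$. By Lemma \ref{diff}, $|\pa_t\bar U|\ls c^{-1}$ on $[0,T]$. Hence $|\bar U-U_*|\le C/c_0\le\eps_1$. We have $\Pi\bar G=0$ and
\[
\pa_t\bar G=\kappa\big[Q(\bar F,\bar G)+Q(\bar G,M_{\bar U})+(Q^c-Q^\infty)(M_{\bar U},M_{\bar U})\big]-\pa_tM_{\bar U}.
\]
By \eqref{coer1} and \eqref{Qdiff},
\[
\ddt|\bar G|_L^2+\delta|\bar G|^2_{\sigma,L}\ls c_0^{-2}\mathrm e^{-2t}\qquad\text{on }[T_1,T].
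\]
Therefore $|\bar F-M_*|_L\le\eps_1/4+C/c_0\le\eps_1/2$ on $[T_1,T]$ if $c_0$ is large. By continuity the solution is global, \eqref{bg} holds, and
\begin{equation}\label{late}
|\bar F-M_*|_L+|\bar U-U_*|\le2\eps_1\qquad\text{for }t\ge T_1.
\end{equation}
Finally $0\le\bar P\le\bar\rho\ls\rho_0a^{-3}$. With \eqref{FLRW} and \eqref{Hdot} this gives \eqref{abounds}. \qed

\smallskip
Put $\mathfrak b(t)=|\bar G(t)|_{\sigma,L}$. Then $\mathfrak b\in L^2(0,\infty)$ and $|\bar F|_{\sigma,L}\ls1+\mathfrak b$.

\begin{corollary}\label{lin}
There is $\zeta\in L^1(0,\infty)$ such that, for $t\ge0$ and $\ell'\in\{\ell_0,\dots,\ell_N\}$,
\[
\kappa\big(Q(\bar F,u)+Q(u,\bar F),w^2_{\ell'}u\big)\le-\delta|u|^2_{\sigma,\ell'}+\big(\tfrac1{40}+\zeta(t)\big)|u|^2_{\ell'}.
\]
The constant $\frac1{40}$ can be omitted if $\Pi u=0$.
\end{corollary}
\begin{proof}
For $t\le T_1$ use \eqref{B3} and \eqref{B2}. For $t\ge T_1$ use \eqref{late} and \eqref{coer1}, and bound the contribution of $Q(u,\bar G)$ by $C\mathfrak b|u|_{\ell'}|u|_{\sigma,\ell'}$. So we can take $\zeta=C(\mathbf 1_{[0,T_1]}+\mathfrak b^2)$.
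\end{proof}

\section{Future stability of the EVML system}\label{s4}

We now fix the FLRW solution. Theorem \ref{thm2} will follow from a local existence result, {\it a priori} estimates and a continuation argument.

\subsection{The local-in-time existence}
The next proposition is proved in Section \ref{s5}, where the energy identities used below are also justified.

\begin{proposition}\label{loc}
There is $\eps_2>0$ with the following property. Let $R\ge1$, and let data for the reduced system be given at a time $t_0\in[0,R]$, with
\[
F_\pm\ge0,\qquad\|h\|_{H^N}+\|D\|_{X_{N-1}}\le\eps_2,\qquad z+\|D\|_{X_N}\le R.
\]
Then there is a unique solution in the energy class on $[t_0,t_0+\tau]$, where $\tau=\tau(R)>0$. It satisfies $F_\pm\ge0$.
\end{proposition}

\subsection{Estimates of the nonlinear terms}
In this subsection $\|h\|_{H^N}$ is small and $j\in\{N-1,N\}$.

\begin{lemma}\label{prod}
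We have
\begin{align}
|\langle Q(f,u),u\rangle_j|&\ls\big(\|f\|_{H_*^{N-1}}\|u\|_{Y_j}+\|f\|_{H^j_*}\|u\|_{Y_{N-1}}\big)\|u\|_{Y_j},\label{P1}\\
|\langle Q(f,u),u'\rangle_j|&\ls\|f\|_{H^j_*}\Big(\sum_{|\alpha|\le j}\int|\pa^\alpha u|^2_{\sigma,L}\dd x\Big)^{1/2}\|u'\|_{Y_j}.\label{P2}
\end{align}
\end{lemma}
\begin{proof}
Consider $Q(\pa^{\alpha'}f,\pa^{\alpha-\alpha'}u)$ tested against $w^2_{\ell_{|\alpha|}}\pa^\alpha u$. If $\alpha'=0$, use \eqref{B1} and $H^2\subset L^\infty$. Otherwise use \eqref{B2}. If $1\le|\alpha'|\le N-3$, put $\pa^{\alpha'}f$ in $L^\infty_x$ and note that $\ell_{|\alpha|}+3\le\ell_{|\alpha-\alpha'|}$. If $|\alpha'|\ge N-2$, then $|\alpha-\alpha'|\le2$ and $|\alpha|\ge5$, so $\ell_{|\alpha|}+3\le\ell_4$. Put $\pa^{\alpha-\alpha'}u$ in $L^\infty_x$, at the cost of $\|u\|_{Y_4}$. This proves \eqref{P1}. Estimate \eqref{P2} follows from \eqref{B2} and the product rule in $H^j(\T^3)$.
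\end{proof}

The lapse satisfies $n^{-2}=-g^{00}$, so $n=1$ wherever $h_{0\mu}=0$ for all $\mu$. Hence
\begin{equation}\label{lapse}
\|n-1\|_{H^N}\ls a^{-1}z,\qquad\|\nabla n\|_{H^N}\ls z.
\end{equation}
In \eqref{vPsi}, the term containing $\omega^I{}_{00}$ equals $-c_0\gamma_pe_I(n)$. All other terms have the factor $a^{-1}O(Z)$. Thus $\Psi$ is a finite sum of products $\psi(t,x)\pi(t,p)$, with
\begin{equation}\label{Psi}
|\pi|\ls\jp,\qquad|\nabla_p\pi|\ls1,\qquad\|\psi\|_{H^{N-1}}\ls a^{-1}z,\qquad\|\psi\|_{H^N}\ls z.
\end{equation}
Similarly $v$ is a finite sum of products of a bounded function of $p$ and a function $\psi'(t,x)$, with $\|\psi'\|_{H^N}\ls a^{-1}$ and $\|\nabla\psi'\|_{H^N}\ls a^{-1}z$. At top order the gravitational force does not decay.

\begin{lemma}\label{transp}
We have
\begin{align}
|\langle\cT u,u\rangle_j|&\ls a^{-1}z\,\|u\|_{X_j}\big(\|u\|_{X_j}+\|u\|_{Y_j}\big)+\mathbf 1_{j=N}\,z\,\|u\|_{Y_{N-1}}\|u\|_{X_N},\label{T1}\\
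|\langle\Psi\cdot\nabla_p\bar F,u\rangle_j|&\ls\big(a^{-1}+\mathbf 1_{j=N}\big)z\,(1+\mathfrak b)\|u\|_{X_j}.\label{T2}
\end{align}
\end{lemma}
\begin{proof}
When all derivatives fall on $u$, integrate by parts and use
\[
|\dv_xv|+w_{\ell'}^{-2}|\dv_p(w_{\ell'}^2\Psi)|\ls a^{-1}z.
\]
The terms $\pa^{\alpha'}v\cdot\nabla_x\pa^{\alpha-\alpha'}u$ with $\alpha'\ne0$ contain at most $|\alpha|$ derivatives of $u$ and need no extra weight. They contribute $Ca^{-1}z\|u\|^2_{X_j}$; when $|\alpha'|=N$ we put $\nabla_xu$ in $L^\infty_x$.

For $\pa^{\alpha'}\Psi\cdot\nabla_p\pa^{\alpha-\alpha'}u$ with $\alpha'\neq0$, use $|\jp\nabla_pu|_{\ell'}\ls|u|_{\sigma,\ell'+3}$, which follows from \eqref{equiv}. Distribute the $L^2_x$ and $L^\infty_x$ norms as in Lemma \ref{prod}. By \eqref{Psi}, the factor $a^{-1}$ is present unless $|\alpha'|=N$. The same two facts give \eqref{T2}.
\end{proof}

\begin{lemma}\label{fields}
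There is a functional $\mathcal E\approx z^2+\|h\|^2_{H^N}$ such that solutions of \eqref{wave} and \eqref{maxwell} satisfy
\begin{equation}\label{Eg}
\ddt\mathcal E\le\Big(\frac1{20}+C\|h\|_{H^N}+Ca^{-1}(1+z)\Big)\mathcal E+Ca^{-1}\|D\|_{X_N}\mathcal E^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{wave} and the description of $S$ after it,
\begin{equation}\label{Rb}
\|\mathcal R\|_{H^N}\ls a\|h\|_{H^N}z+z^2+a^{-1}\big(\|h\|_{H^N}+z+\|D\|_{X_N}\big).
\end{equation}
Put $\phi_\mu=ah_{0\mu}$. The components $0\mu$ of \eqref{wave} read $\mathcal Wh_{0\mu}+2a\pa_0h_{0\mu}+2a^2h_{0\mu}=\mathcal R_{0\mu}$. Since $\pa_0a=a^2H$ and $\pa_0^2a=a^3(2H^2+\dot H)$, we get $\mathcal W\phi_\mu=a\mathcal R'_\mu$, where
\[
\mathcal R'_\mu=\mathcal R_{0\mu}+2a(H-1)\pa_0h_{0\mu}-2aH\beta^i\pa_ih_{0\mu}+a^2(2H^2+\dot H-2)h_{0\mu}.
\]
By \eqref{abounds}, $\mathcal R'$ also obeys \eqref{Rb}. The spatial components are
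\[
\mathcal Wh_{ij}=-2a\pa_0h_{ij}-2a\phi_0\delta_{ij}+\mathcal R_{ij}.
\]
For a scalar $\psi$ let $\mathsf e[\psi]=\sum_{|\alpha|\le N}\int\big(|\pa_0\pa^\alpha\psi|^2+n^2g^{ij}\pa_i\pa^\alpha\psi\,\pa_j\pa^\alpha\psi\big)\dd x$. Integration by parts and the usual commutator estimate give
\[
\pa_0\mathsf e[\psi]\le2\langle\mathcal W\psi,\pa_0\psi\rangle_{H^N}+Cz\,\mathsf e[\psi].
\]
Define $I_1=a^{-2}\sum_\mu\mathsf e[\phi_\mu]$, $I_2=\sum_\mu\|\phi_\mu\|^2_{H^N}$, $I_3=\sum_{i,j}\mathsf e[h_{ij}]$, and, with $s=1/70$,
\[
\mathcal E=I_1+sI_2+s^2I_3+\|h\|^2_{H^N}+\|(E,B)\|^2_{H^N}.
\]
Since $\pa_0h_{0\mu}=a^{-1}\pa_0\phi_\mu-H\phi_\mu$, we have $\mathcal E\approx z^2+\|h\|^2_{H^N}$. Recall that $\pa_t=a^{-1}\pa_0$ and $H\ge1$. Up to errors of size $Ca^{-1}(\|\mathcal R\|_{H^N}+\|\mathcal R'\|_{H^N}+z^2)\mathcal E^{1/2}$,
\[
\dot I_1\le-2I_1,\qquad\dot I_2\le2\sqrt{I_1I_2},\qquad\dot I_3\le-4\sum_{i,j}\|\pa_0h_{ij}\|^2_{H^N}-4\sum_i\langle\phi_0,\pa_0h_{ii}\rangle_{H^N}\le3I_2.
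\]
These main terms contribute at most $\frac72s^2I_2\le\frac1{20}\mathcal E$ to $\dot{\mathcal E}$. Finally $\|\pa_th\|_{H^N}\le a^{-1}z$, and the symmetric hyperbolic system \eqref{maxwell} gives
\[
\ddt\|(E,B)\|^2_{H^N}\ls a^{-1}\big(z^3+z\|D\|_{X_N}\big).
\]
Together with \eqref{Rb} this proves \eqref{Eg}.
\end{proof}

\subsection{{\it A priori} estimates}
Let $U=\Pi F$, and split the perturbation as
\[
D=m+W,\qquad m=M_U-M_{\bar U},\qquad\Pi W=0.
\]
We assume that on $[0,T]$
\begin{equation}\label{boot}
\|h\|_{H^N}+\|U-\bar U\|_{H^{N-1}}+\|W\|_{X_{N-1}}+\Big(\int_0^t\|W\|^2_{Y_{N-1}}\Big)^{1/2}+\mathrm e^{-t/4}\big(z+\|D\|_{X_N}\big)\le\sqrt\eps.
\end{equation}

\begin{proposition}\label{apriori}
If $\eps$ is small and \eqref{boot} holds, then its left side is at most $C\eps$ on $[0,T]$, where $C$ does not depend on $T$ or $\eps$.
\end{proposition}
\begin{proof}
By \eqref{data}, the left side is $\ls\eps$ at $t=0$. Below, $\zeta$ denotes any nonnegative function with $\int_0^T\zeta\le C$. Examples are $\mathfrak b^2$, $\|W\|^2_{Y_{N-1}}$ and $\mathrm e^{-3t/4}$. Since $M_U$ is a Schwartz function depending smoothly on $U$, Moser's inequality gives
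\begin{equation}\label{mb}
\|m\|_{H^{N-1}_xH^1_{\ell'}}\ls\|U-\bar U\|_{H^{N-1}},\qquad\|\nabla_xm\|_{H^{N-1}_xL^2_{\ell'}}\ls\|D\|_{X_N}
\end{equation}
for each $\ell'$. Put $\Theta=(n-1)F$, so that $nQ(F,F)=Q(F+\Theta,F)$. By \eqref{boot}, \eqref{mb} and \eqref{lapse},
\begin{equation}\label{cons}
\|D\|_{X_{N-1}}\ls\sqrt\eps,\qquad\|D\|^2_{Y_{N-1}}\ls\eps+\zeta,\qquad\|\Theta\|_{H^N_*}\ls\mathrm e^{-3t/4}z\le\sqrt\eps.
\end{equation}

\step{Step 1. Highest order estimates.}
Subtracting \eqref{FLRW} from \eqref{kinetic}, we get
\[
\pa_tD+\cT D=\kappa\big[Q(\bar F,D)+Q(D,\bar F)+Q(D+\Theta,D)+Q(\Theta,\bar F)\big]-\Psi\cdot\nabla_p\bar F.
\]
Take the inner product with $D$ in $X_N$. Since $\bar F$ does not depend on $x$, Corollary \ref{lin} applies to each $\pa^\alpha D$. With Lemmas \ref{prod} and \ref{transp} and \eqref{cons},
\begin{align*}
\frac12\ddt\|D\|^2_{X_N}+\delta\|D\|^2_{Y_N}\le{}&\big(\tfrac1{40}+\zeta\big)\|D\|^2_{X_N}+C\sqrt\eps\|D\|^2_{Y_N}+C\big(\|D\|_{X_N}+z\big)\|D\|_{Y_{N-1}}\|D\|_{Y_N}\\
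&+C\mathrm e^{-3t/4}\big(z(1+\mathfrak b)+\|D\|_{X_N}\big)\|D\|_{Y_N}\\
&+Cz\big(1+\mathfrak b+\|D\|_{Y_{N-1}}\big)\|D\|_{X_N}.
\end{align*}
Young's inequality and \eqref{cons} give
\[
\ddt\|D\|^2_{X_N}\le\big(\tfrac1{10}+C\eps+\zeta\big)\|D\|^2_{X_N}+C_2(1+\zeta)z^2.
\]
The coefficient of $z^2$ is neither small nor integrable. However, $D$ enters \eqref{Eg} only with the integrable factor $a^{-1}$. Choose $s_1>0$ so small that $s_1C_2z^2\le\mathcal E/10$. Then $\widetilde{\mathcal E}=\mathcal E+s_1\|D\|^2_{X_N}$ satisfies
\[
\ddt\widetilde{\mathcal E}\le\big(\tfrac15+C\sqrt\eps+\zeta\big)\widetilde{\mathcal E}\le\big(\tfrac12+\zeta\big)\widetilde{\mathcal E}.
\]
Gronwall's lemma and $\|\pa_th\|_{H^N}\le a^{-1}z$ yield
\begin{equation}\label{top}
z+\|D\|_{X_N}\ls\eps\mathrm e^{t/4},\qquad\|\pa_th\|_{H^N}\ls\eps\mathrm e^{-3t/4},\qquad\|h\|_{H^N}\ls\eps.
\end{equation}
In particular $\|\Theta\|_{H^N_*}\ls\eps\mathrm e^{-t/2}$.

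\step{Step 2. Macroscopic estimates.}
By Lemma \ref{diff},
\[
\pa_t(U-\bar U)=-\Pi(v\cdot\nabla_xD)-\Pi(\Psi\cdot\nabla_pF)+\kappa c^{-1}\big(n\mathsf B_c(F,F)-\mathsf B_c(\bar F,\bar F)\big).
\]
Integrate by parts in $p$ in the second term. By \eqref{lapse}, \eqref{Psi} and \eqref{top},
\begin{equation}\label{macro}
\|\pa_t(U-\bar U)\|_{H^{N-1}}\ls a^{-1}\big(\|D\|_{X_N}+z\big)\ls\eps\mathrm e^{-3t/4},\qquad\|U-\bar U\|_{H^{N-1}}\ls\eps.
\end{equation}
With $M'$ the derivative of $U\mapsto M_U$, we have
\[
\pa_tm=M'_U\,\pa_t(U-\bar U)+(M'_U-M'_{\bar U})\,\pa_t\bar U.
\]
Hence \eqref{bg}, \eqref{Psi}, \eqref{mb}, \eqref{top} and \eqref{macro} give
\begin{equation}\label{mt}
\|(\pa_t+\cT)m\|_{X_{N-1}}\ls\eps\mathrm e^{-3t/4}.
\end{equation}

\step{Step 3. Microscopic estimates.}
We have $F=\bar F+m+W$ and $\bar F+m=M_U+\bar G$. Therefore
\[
\pa_tW+\cT W=\kappa\big[Q(\bar F,W)+Q(W,\bar F)+Q(D+\Theta,W)+Q(W,m)+\Sigma\big]-\Psi\cdot\nabla_p\bar F-(\pa_t+\cT)m,
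\]
where
\[
\Sigma=Q(\Theta,\bar F+m)+Q(m,\bar G)+Q(\bar G,m)+(Q^c-Q^\infty)(M_U,m)+(Q^c-Q^\infty)(m,M_{\bar U}).
\]
The last two terms equal $Q^c(M_U,M_U)-Q^c(M_{\bar U},M_{\bar U})$, because $Q^\infty$ vanishes on Maxwellians. By \eqref{P2}, \eqref{Qdiff}, \eqref{mb} and \eqref{macro},
\[
|\langle\Sigma,W\rangle_{N-1}|\ls\eps\big(\mathrm e^{-t/2}+\mathfrak b\big)\|W\|_{Y_{N-1}}.
\]
By \eqref{P1} and \eqref{P2}, the terms $Q(D+\Theta,W)$ and $Q(W,m)$ contribute $C\sqrt\eps\|W\|^2_{Y_{N-1}}$. Since $\Pi\pa^\alpha W=0$, Corollary \ref{lin} applies without the constant $\frac1{40}$. Using also Lemma \ref{transp} with $j=N-1$, \eqref{top} and \eqref{mt}, we arrive at
\[
\ddt\|W\|^2_{X_{N-1}}+\delta\|W\|^2_{Y_{N-1}}\le\zeta\big(\|W\|^2_{X_{N-1}}+\eps^2\big).
\]
Thus $\|W\|^2_{X_{N-1}}+\int_0^t\|W\|^2_{Y_{N-1}}\ls\eps^2$. With \eqref{top} and \eqref{macro}, this proves the proposition.
\end{proof}

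\subsection{Proof of Theorem \ref{thm2}}\

\step{Step 1. Global existence.}
For small $\eps$, Propositions \ref{loc} and \ref{apriori} and a continuity argument give a unique global solution of the reduced system, with $F_\pm\ge0$. It satisfies \eqref{top} and \eqref{macro} for all $t$, and $\|D\|_{X_{N-1}}\ls\eps$. By \eqref{top}, $h$ converges in $H^N$, and $\|h_{0\mu}\|_{H^N}\le a^{-1}z\to0$. By \eqref{maxwell},
\[
\|\pa_t(E,B)\|_{H^{N-1}}\ls a^{-1}\big(z+z^2+\|D\|_{X_N}\big)\ls\eps\mathrm e^{-t/2}.
\]
So $(E,B)$ converges in $H^{N-1}$, and \eqref{stab} holds.

\step{Step 2. Propagation of the constraints and the gauge.}
By \eqref{kinetic} and \eqref{weak}, the moments of $F$ occurring in $J$ and $T$ are $C^1$ in $t$ with values in $H^{N-1}$. The same holds for $\bar F$. Hence $a$ and, by \eqref{wave}, $h$ are of class $C^3$.

The kinetic equations give $\dv J=0$. So the two three-forms whose vanishing expresses the Maxwell equations are closed. By \eqref{maxwell} their contractions with $e_0$ vanish. By Cartan's formula they are transported along $e_0$, and by \eqref{constr} they vanish initially. Thus the Maxwell equations hold, and consequently $\dv T=0$.

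The rest is the standard argument for wave gauges; see \cite{R08,R13}. By \eqref{reduced},
\[
\big(\mathrm{Ric}(\tilde g)-\tfrac12R(\tilde g)\tilde g+3\tilde g-T\big)_{\mu\nu}=-\tilde\nabla_{(\mu}\mathcal G_{\nu)}+\tfrac12\tilde g_{\mu\nu}\tilde g^{\alpha\beta}\tilde\nabla_\alpha\mathcal G_\beta+\text{terms linear in }\mathcal G.
\]
The left side is divergence free. Hence $\mathcal G$ solves a linear homogeneous system of wave equations. At $t=0$ we have $\mathcal G=0$ by \eqref{data}. By \eqref{constr} the normal components of the left side vanish there, which gives $\pa_0\mathcal G=0$. Therefore $\mathcal G\equiv0$, and \eqref{EVML} holds.

\step{Step 3. Geodesic completeness.}
Let a future directed causal geodesic have squared length $-k$, with $k\in\{0,1\}$. Its comoving momentum solves $\mathrm dp/\mathrm dt=\Psi$, where $\Psi$ is given by \eqref{vPsi} with $e=0$ and $p^0=\sqrt{kc^2+|p|^2}$. By \eqref{lapse} and \eqref{top},
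\[
|\mathrm dp/\mathrm dt|\ls\mathrm e^{-3t/4}(1+|p|).
\]
So the geodesic exists for all $t$, and $p$ is bounded. The derivative of its affine parameter with respect to $t$ is $nc/p^0$, which is bounded below by a positive constant. Hence the geodesic is future complete.

\step{Step 4. Time decay.}
By \eqref{bg} and \eqref{macro}, $\|\pa_tU\|_{H^{N-1}}\ls\mathrm e^{-3t/4}$. So $U$ converges to some $U_\infty$ in $H^{N-1}$ at the same rate. The function $G=F-M_U=\bar G+W$ satisfies $\Pi G=0$ and
\[
\pa_tG+\cT G=\kappa n\big[Q(F,G)+Q(G,M_U)+(Q^c-Q^\infty)(M_U,M_U)\big]-(\pa_t+\cT)M_U.
\]
For $t\ge T_1$ and small $\eps$, \eqref{late} and \eqref{stab} allow us to apply \eqref{coer1} at every $x$. The norm $\|G\|_{L^2_xL^2_{\ell_0}}$ is bounded. The transport term and the sources are estimated as in Proposition \ref{apriori}. So $y=\|G\|^2_{L^2_xL^2_\ell}$ satisfies
\[
\dot y+\delta\int|G|^2_{\sigma,\ell}\dd x\ls\mathrm e^{-3t/4}.
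\]
Interpolating between the weights $\ell-\frac32$ and $\ell_0=\ell+3N$, and using \eqref{equiv}, we get $y^{1+1/(2N)}\ls\int|G|^2_{\sigma,\ell}\dd x$. Thus
\[
\dot y+\delta y^{1+1/(2N)}\ls\mathrm e^{-3t/4}.
\]
For large $A$, the function $A(1+t)^{-2N}$ is a supersolution. Hence $y\ls(1+t)^{-2N}$, and \eqref{therm} follows. \qed

\section{Appendix}\label{s5}

We prove the two local existence results. Of Sections \ref{s3} and \ref{s4}, the homogeneous result uses nothing. The result for the reduced system uses only Theorem \ref{thm1}, Lemmas \ref{prod} and \ref{transp}, and the bound \eqref{Rb}.

\subsection{The linear kinetic equation}
Work on a compact time interval. Let $v,\Psi$ be given by \eqref{vPsi}, with $\|h\|_{H^N}$ small and $z$ bounded. Let $f\in L^\infty_tH^N_*$, with $\|f\|_{H^{N-1}_*}$ sufficiently small. Consider
\begin{equation}\label{linear}
\pa_tu+\cT u=\kappa Q(\bar F+f,u).
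\end{equation}

\begin{lemma}\label{linlem}
For data in $X_N$, equation \eqref{linear} has a unique solution $u\in C_tX_N\cap L^2_tY_N$. It is nonnegative if the data are, and the energy identities in $X_j$ hold. The same is true in $L^2_L$ for the $x$-independent equation $\pa_tu=k(t)Q(f,u)$, if $k\approx1$ and $f(t)$ satisfies the hypotheses of \eqref{B3} uniformly.
\end{lemma}
\begin{proof}
Start with Schwartz data, and add $s(\Delta_x+\Delta_p-\jp^2)u$, $s>0$, to the right side. In $L^2_xL^2_{\ell_0}$ the resulting bilinear form is bounded on the space of $u$ such that $\nabla_{x,p}u$ and $\jp u$ belong to $L^2_xL^2_{\ell_0}$. This follows from Lemma \ref{coeff} and \eqref{Psi}. By \eqref{B3} and \eqref{B1}, the form satisfies a G\aa rding inequality there. J.-L. Lions' theorem gives a solution, and difference quotients give $N$ derivatives in $x$. Testing with the negative part of $u$ shows that the sign is preserved.

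In each weighted estimate the added term contributes at most $Cs\|u\|^2_{X_j}$. So \eqref{B3}, \eqref{P1} and \eqref{T1}, first for $j=N-1$ and then for $j=N$, give bounds in $L^\infty_tX_N\cap L^2_tY_N$ that do not depend on $s$. Letting $s\to0$ and approximating the data, we obtain a solution.

To justify the energy identity, multiply the equation for $\pa^\alpha u$ by a cutoff $\chi(p/R)$ and mollify in $x$. On the support of the cutoff, $\pa^\alpha u\in L^2_{t,x}H^1_p$ and $(\pa_t+v\cdot\nabla_x)\pa^\alpha u\in L^2_{t,x}H^{-1}_p$. Since $v$ is Lipschitz in $x$, Friedrichs' commutator lemma allows us to remove the mollifier. It also gives continuity in time of the truncated function. The derivatives of the cutoff are $O(\jp^{-1})$. So they produce terms of the same type as those coming from $\nabla\log w_{\ell'}$, restricted to $|p|\ge R$. Their time integrals tend to zero by dominated convergence. This proves the energy identity, and with it continuity in $X_N$ and uniqueness.

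The $x$-independent case is proved in the same way, using only \eqref{B3}.
\end{proof}

The same cutoff argument justifies the energy identities for $D$, $W$, $G$, $\bar G$ and for differences of solutions.

\subsection{The homogeneous problem}

\begin{proposition}\label{lochom}
Let $\bar F\ge0$ be radial at some time, with $\int\bar F=1$ and $|\bar F|_L\le R$. Then \eqref{FLRW} has a unique solution with $\bar F\in C_tL^2_L$ and $|\bar F|_{\sigma,L}\in L^2_t$, on an interval whose length depends only on $R$ and the parameters. It remains nonnegative and radial, with mass one.
\end{proposition}
\begin{proof}
Use $s=\log a$ as the time. The equation becomes $\pa_s\bar F=\kappa H^{-1}Q^c(\bar F,\bar F)$. Now $c=c_0\mathrm e^s$ is known, and $H^{-1}\in(0,1]$ is a Lipschitz function of $\bar F$ on the nonnegative cone of $L^2_{10}$. Consider the set of nonnegative radial $F(s)$ with mass one and $|F|_L\le2R$. It is convex and closed in $L^2_sL^2_{10}$. Let $F'$ solve $\pa_sF'=\kappa H[F]^{-1}Q^c(F,F')$ with the given data.

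By Lemma \ref{linlem} and \eqref{B3}, the map $F\mapsto F'$ preserves this set on a short interval, and $|F'|_{\sigma,L}$ is bounded in $L^2_s$. By the Aubin-Lions lemma the image is relatively compact. For two inputs, \eqref{B3} and \eqref{B2} give
\[
\frac{\mathrm d}{\mathrm ds}|F_1'-F_2'|^2_{L-3}\ls|F_1'-F_2'|^2_{L-3}+|F_2'|^2_{\sigma,L}\,|F_1-F_2|^2_{10}.
\]
By dominated convergence the map is continuous, so Schauder's theorem gives a fixed point. The same inequality gives uniqueness. Finally, recover $t$ from $\mathrm dt=\mathrm ds/H$.
\end{proof}

\subsection{Proof of Proposition \ref{loc}}
On $[t_0,t_0+\tau]$ consider the convex set of $(h,E,B,D)$ with
\[
\|h\|_{H^N}\le2\eps_2,\qquad\|(\pa h,E,B)\|_{H^N}\le R_1,\qquad\|D\|_{X_{N-1}}\le2\eps_2,\qquad\|D\|_{X_N}\le2R.
\]
Give it the topology of $L^2_{t,x}$ for $(h,\pa h,E,B)$ and of $L^2_{t,x}L^2_{10}$ for $D$. It is then closed. Given an element, define $(h',E',B',F')$, with the prescribed data, as follows. In \eqref{wave} and \eqref{maxwell}, evaluate the coefficients of the principal parts, and all other terms, at the given element, and solve the resulting linear equations. Let $F'$ solve \eqref{linear} with $f=nF-\bar F$.

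By \eqref{Rb} and the linear hyperbolic theory,
\[
\|(\pa h',E',B')\|_{H^N}\le CR+o(1),\qquad\|h'\|_{H^N}\le\eps_2+o(1).
\]
Here and below $o(1)\to0$ as $\tau\to0$, for fixed $R$ and $R_1$, uniformly in $t_0\le R$. Take $R_1=2CR$. Next, $\|f\|_{H^{N-1}_*}\ls\eps_2$ and $\|f\|_{H^N_*}\ls R$, and $D'=F'-\bar F$ solves
\[
\pa_tD'+\cT D'=\kappa\big[Q(\bar F,D')+Q(f,D')+Q(f,\bar F)\big]-\Psi\cdot\nabla_p\bar F.
\]
For small $\eps_2$, \eqref{B3} and Lemmas \ref{prod} and \ref{transp} give
\[
\ddt\|D'\|^2_{X_j}+\delta\|D'\|^2_{Y_j}\le C_R\big(\|D'\|^2_{X_j}+1+\mathfrak b^2\big)+\mathbf 1_{j=N}\,CR^2\|D'\|^2_{Y_{N-1}},
\]
where $C$ does not depend on $R$. Taking $j=N-1$ and then $j=N$, we obtain
\[
\|D'\|^2_{X_{N-1}}+\delta\int_{t_0}^t\|D'\|^2_{Y_{N-1}}\le\eps_2^2+o(1),\qquad\|D'\|^2_{X_N}\le R^2(1+C\eps_2^2)+o(1).
\]
So the set is preserved if $\eps_2$, and then $\tau$, are small. Also $D'$ is bounded in $L^2_tY_N$. The equations bound the time derivatives in negative Sobolev norms, so the image is relatively compact by the Aubin-Lions lemma.

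For two inputs, let
\[
\Delta=\|(h,\pa h,E,B)_1-(h,\pa h,E,B)_2\|^2_{L^2}+\|D_1-D_2\|^2_{L^2_xL^2_{10}}.
\]
Let $\Delta'$ be an equivalent energy for the difference of the outputs, with the weight $\ell$ in place of $10$. The difference $u=F'_1-F'_2$ solves \eqref{linear} for the first input, with the additional source
\[
\kappa Q(f_1-f_2,F_2')-(\cT_1-\cT_2)F_2'.
\]
By \eqref{B1}--\eqref{B3} and the $L^2$ estimates for the hyperbolic equations,
\[
\ddt\Delta'\le C_R(1+\Xi)(\Delta'+\Delta),\qquad\Xi(t)=\sup_x|F_2'|^2_{\sigma,\ell+3}\in L^1_t.
\]
Since $\Delta$ is uniformly bounded, dominated convergence shows that the map is continuous. Schauder's theorem gives a fixed point. Being an output, it lies in the energy class and has $F_\pm\ge0$. For two solutions we have $\Delta\ls\Delta'$, so the same inequality gives uniqueness. \qed

\end{document}
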